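\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dt}{\partial_t}
\newcommand{\nb}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}

\title[Generic blowup for focusing stochastic NLW]
{Generic blowup for the focusing stochastic nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

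\begin{abstract}
We study the focusing stochastic nonlinear wave equations (SNLW) in dimensions $d\le 3$, with an arbitrary power $p>1$ and an additive noise which is white in time and regular in space. We prove that, for any smooth initial data, the solution almost surely blows up in finite time, at a single point, with the rate and the profile of the associated ODE. As an application of the argument, we show that ODE blowup is generic for the deterministic equation, as predicted numerically by Bizo\'n, Chmaj, and Tabor. No symmetry or smallness is assumed, and the energy-critical and supercritical powers are included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Focusing stochastic nonlinear wave equations}

This paper is concerned with the formation of singularities for the focusing stochastic nonlinear wave equation (SNLW) on $\T^d=(\R/\Z)^d$, $d=1,2,3$:
\begin{equation}\label{SNLW}
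\begin{cases}
\dt^2u-\Delta u=|u|^{p-1}u+\Phi\xi\\
(u,\dt u)|_{t=0}=(\phi_0,\phi_1)\in\HH^s:=H^s\times H^{s-1}.
\end{cases}
\end{equation}
Here $p>1$, $\xi$ is a space-time white noise, $\Phi$ is a bounded operator on $L^2(\T^d)$, and all functions are real-valued.

For $d=2$ and a monomial nonlinearity of either sign, Gubinelli, Koch, and Oh \cite{GKO} constructed Wick renormalized solutions up to a positive stopping time. They treated both the projection $\Phi=\PP_N$ onto the frequencies $\{|n|\le N\}$ and the limit $\Phi=\mathrm{Id}$. With Tolomeo \cite{GKOT}, they showed that the defocusing cubic solutions are global. For the focusing sign, the local theory leaves two basic questions: does the solution break down, and if so, how? There are results on the occurrence of blowup for stochastic wave equations, such as \cite{Chow,FN}, but they do not describe the singularity.

We work with the mild formulation of \eqref{SNLW}. Set
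\[
f(u)=|u|^{p-1}u,\qquad S(t)=\frac{\sin(t|\nb|)}{|\nb|},\qquad
\I_{t_0}F(t)=\int_{t_0}^tS(t-t')F(t')\,dt',
\]
and $\I=\I_0$. Let $\Psi=\I(\Phi\xi)$ be the stochastic convolution. Then \eqref{SNLW} reads
\begin{equation}\label{mild}
u=z+\I f(u),
\end{equation}
where $z=S'(t)\phi_0+S(t)\phi_1+\Psi$. We call $z$ the \emph{datum}. If $z$ is continuous, then \eqref{mild} has a unique continuous solution on a maximal interval $[0,T)$, and this solution is unbounded when $T<\infty$. In that case, $x_0$ is a \emph{blowup point} if $u$ is unbounded in every neighborhood of $(T,x_0)$.

\subsection{ODE blowup}

The deterministic equation
\begin{equation}\label{NLW}
\dt^2u-\Delta u=|u|^{p-1}u
\end{equation}
has the solutions $\pm\kappa(T-t)^{-\al}$, where
\[
\al=\frac2{p-1}\qquad\text{and}\qquad\kappa^{p-1}=\al(\al+1).
\]

\begin{definition}\label{DEF}
A $C^1$ solution $u$ with lifespan $T<\infty$ has \emph{ODE blowup} if the following hold for some $\iota\in\{\pm1\}$.
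\begin{itemize}
\item[(a)] $\iota u$ is bounded from below on $[0,T)$.
\item[(b)] As $t\uparrow T$, we have $(T-t)^\al\|u(t)\|_{L^\infty}\to\kappa$ and $(T-t)^{\al+1}\|\nb u(t)\|_{L^\infty}\to0$.
\item[(c)] For every blowup point $x_0$, as $r\downarrow0$,
\[
r^\al u(T+rt,x_0+rx)\longrightarrow\iota\kappa|t|^{-\al}\qquad\text{in }C^1_{\rm loc}\big((-\infty,0)\times\R^d\big).
\]
\end{itemize}
\end{definition}

Equation \eqref{NLW} also has singularities of other kinds. In three dimensions, there are type~II solutions for $p=5$ \cite{KST} and infinitely many self-similar profiles for odd $p\ge7$ \cite{BMW}. On the basis of radial numerical simulations in three dimensions, Bizo\'n, Chmaj, and Tabor \cite{BCT} predicted that ODE blowup is nevertheless the generic one, whether $p$ is subcritical, critical, or supercritical.

The rigorous results fall into three groups. Caffarelli and Friedman \cite{CF} obtained the ODE behavior for $d\le3$ under sign and monotonicity conditions on the data. Merle and Zaag \cite{MZ1,MZ2} determined the blowup rate for general data when $p\le1+\frac4{d-1}$, and the profile when $d=1$ \cite{MZ3}; see \cite{KSV} for weaker bounds at larger energy-subcritical powers. Finally, ODE blowup is stable under small perturbations, by the works of Donninger and Sch\"orkhuber \cite{DS1,DS2}, Donninger \cite{Do}, and Ostermann \cite{Os}; see Bringmann \cite{Br} for random perturbations. To our knowledge, genericity was not known for any $p$ when $d\ge2$. For $p>1+\frac4{d-1}$, neither was the generic rate.

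\subsection{Main results}

Our first result says that an additive noise, however weak, selects ODE blowup.

\begin{theorem}\label{THM:1}
Let $d\le3$, $p>1$, $s>\frac d2$, and $(\phi_0,\phi_1)\in\HH^s(\T^d)$. Suppose that the range of $\Phi$ contains the constant functions and that $\Psi$ is almost surely continuous. Then the solution $u$ to \eqref{SNLW} almost surely has the following properties.
\begin{itemize}
\item[(i)] Its lifespan $T$ is finite, and $u$ is bounded from one side on $[0,T)$.
\item[(ii)] If the range of $\Phi$ contains $C^\infty(\T^d)$, then there is exactly one blowup point.
\item[(iii)] If $s>1+\frac d2$ and $\Psi$ is almost surely $C^1$, then $u$ has ODE blowup.
\end{itemize}
\end{theorem}

For $\Phi=\langle\nb\rangle^{-\gamma}$ with $\gamma\ge0$, Kolmogorov's criterion shows that $\Psi$ is continuous if $\gamma>\frac d2-1$ and is $C^1$ if $\gamma>\frac d2$. Thus all three conclusions hold for $\gamma>\frac d2$ and smooth data. Parts (i) and (ii) also cover space-time white noise for $d=1$, and every $\gamma>0$ for $d=2$.

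The proof is pathwise, and it also applies without noise.

\begin{theorem}\label{THM:2}
Let $d\le3$, $p>1$, and $s>1+\frac d2$. On $\T^d$ or $\R^d$, let $\mathcal O$ be the interior in $\HH^s$ of the set of initial data for which the solution to \eqref{NLW} has ODE blowup.
\begin{itemize}
\item[(i)] For every $(\phi_0,\phi_1)\in\HH^s(\T^d)$, we have $(\phi_0+a,\phi_1)\in\mathcal O$ for almost every $a\in\R$. In particular, $\mathcal O$ is open and dense in $\HH^s(\T^d)$.
\item[(ii)] On $\R^d$, the closure of $\mathcal O$ contains all the initial data in $\HH^s(\R^d)$ with finite lifespan.
\end{itemize}
\end{theorem}

Next, consider the focusing case of the truncated Wick ordered SNLW from \cite{GKO}:
\begin{equation}\label{Wick}
\begin{cases}
\dt^2u-\Delta u=H_k(u;\sigma_N(t))+\PP_N\xi\\
(u,\dt u)|_{t=0}=(\PP_N\phi_0,\PP_N\phi_1)
\end{cases}
\qquad\text{on }\T^2.
\end{equation}
Here $H_k(\,\cdot\,;\sigma)$ is the $k$th Hermite polynomial with variance $\sigma$, and $\sigma_N(t)$ is the variance of the truncated stochastic convolution.

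\begin{theorem}\label{THM:3}
Let $k\ge3$ be odd and $N\in\mathbb N$. Almost surely, the solution to \eqref{Wick} is either global or has ODE blowup with $p=k$.
\end{theorem}

Let us describe the argument. For $d\le3$, the operator $\I$ preserves positivity, so the solution to \eqref{mild} is increasing in $z$. We use this in three ways.

First, the lifespan $T_a$ of the datum $z+a$ is strictly increasing up to one value of $a$ and strictly decreasing after it. Away from this value, the solution is bounded from one side by a neighboring solution which lives longer. Moreover, $T_a$ is differentiable almost everywhere.

Second, a translation by $y$ changes the datum by $O(|y|)$, and so it is dominated by a shift of $a$ of that size. Where $T_a$ is differentiable, this turns an elementary bound on spatial averages into the pointwise bound $|u|\les(T-t)^{-\al}$.

Third, this bound forces $u$ to have a sign near each blowup point. There we can use the convexity of $f$ to show that $\nb u$ is negligible, which leaves the ODE. No Lyapunov functional or spectral analysis is needed, and this is why $p$ is unrestricted.

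The use of positivity for wave equations goes back to Keller \cite{Ke} and John \cite{John}. Comparing derivatives of $u$ through positivity, rescaling, and exploiting convexity are ideas of Caffarelli and Friedman \cite{CF}. The parameter $a$ takes over the role played by their monotonicity assumption. Monotone families have given generic results for the radial heat equation \cite{MM}, the obstacle problem \cite{FRS}, and mean curvature flow \cite{CCMS}. The appeal to almost everywhere differentiability is in the spirit of Struwe's monotonicity trick \cite{St}.

Section \ref{SEC:2} studies the lifespan as a function of the datum. Theorems \ref{THM:1}, \ref{THM:2}, and \ref{THM:3} are proved in Sections \ref{SEC:3}, \ref{SEC:4}, and \ref{SEC:5}, respectively. Two remarks on their scope are in order.

\begin{remark}
Exceptional data do exist in Theorem \ref{THM:2}. For instance, a solution which is odd in $x$ and blows up violates (a). The perturbation used for (ii) can be taken radial, so the density statement also holds within the radial class considered in \cite{BCT}.
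\end{remark}

\begin{remark}
Theorem \ref{THM:3} is not uniform in $N$, and we do not prove it for the limiting Wick ordered equation with space-time white noise on $\T^2$. There $\Psi$ is not a function, and the intervals on which our comparison principle holds shrink as $N\to\infty$. All our results concern the first blowup time only.
\end{remark}

\section{On the lifespan}\label{SEC:2}

We regard functions on $\T^d$ as periodic functions on $\R^d$; the size of the period is immaterial. Let $\C$ and $\C^1$ be the spaces of continuous and $C^1$ functions on $[0,\infty)\times\T^d$. We write $B(x,r)$ for the closed ball, and
\[
\Gamma(T,x_0)=\{(t,x):0\le t<T,\ |x-x_0|\le T-t\}.
\]

\subsection{Comparison principle}

By the formulas of d'Alembert, Poisson, and Kirchhoff,
\begin{equation}\label{kernel}
\begin{split}
S(t)g(x)&=t\int g(x-ty)\,d\mu(y),\\
S'(t)g(x)&=\int(g-ty\cdot\nb g)(x-ty)\,d\mu(y),
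\end{split}
\end{equation}
where $\mu$ is a probability measure on $B(0,1)$ whose support contains the unit sphere. The operator $\I\circ\I$ is the convolution with the fundamental solution of $(\dt^2-\Delta)^2$:
\begin{equation}\label{E}
E(t,x)=c_d\,(t^2-|x|^2)^{\frac{3-d}2}\ind_{\{|x|<t\}}.
\end{equation}
Note that $E$ is locally bounded.

We call $\Omega\subset[t_0,\infty)\times\R^d$ \emph{causal} if, together with any point $(t,x)$, it contains the compact cone $\{(t',x'):t_0\le t'\le t,\ |x'-x|\le t-t'\}$.

\begin{lemma}\label{LEM:comp}
Let $u$ and $w$ be continuous on a causal set $\Omega$.
\begin{itemize}
\item[(i)] Let $g=g(t,x,u)$ be nondecreasing in $u$, with $g$ and $\partial_ug$ continuous. If $u-\I_{t_0}g(u)\le w-\I_{t_0}g(w)$ on $\Omega$, then $u\le w$ on $\Omega$.
\item[(ii)] Suppose that $\Omega\subset\{t\le t_0+H\}$ and $|u|\le A$. There are $\eps_0,C>0$, depending only on $A$, $H$, and $p$, with the following property. If $u-\I_{t_0}f(u)$ and $w-\I_{t_0}f(w)$ differ by at most $\eps\le\eps_0$ on $\Omega$, then $|u-w|\le C\eps$ on $\Omega$.
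\end{itemize}
\end{lemma}

\begin{proof}
Fix a compact cone in $\Omega$. For (i), let $e(t)$ be the maximum of $(u-w)_+$ on the part of the cone below time $t$. Since $g(u)-g(w)\le L(u-w)_+$ on the cone, \eqref{kernel} gives $e(t)\le L\int_{t_0}^t(t-t')e(t')\,dt'$. Hence $e=0$.

For (ii), define $e$ using $|u-w|$. As long as $e\le1$, we have $e(t)\le\eps+L\int_{t_0}^t(t-t')e(t')\,dt'$ with $L=p(A+1)^{p-1}$. We conclude by Gronwall's inequality and continuity.
\end{proof}

For $z\in\C$, Picard iteration gives the maximal solution $u[z]$ to \eqref{mild}, with lifespan $T(z)\in(0,\infty]$. Clearly $u[-z]=-u[z]$, and $T$ is lower semicontinuous by Lemma \ref{LEM:comp}\,(ii). If $z\in\C^1$, then $u=u[z]$ is $C^1$ and
\begin{equation}\label{grad}
\nb u=\nb z+\I(f'(u)\nb u).
\end{equation}
Moreover, $z\mapsto u$ is continuous for the $C^1$ norms on compact subintervals of $[0,T(z))$.

By Lemma \ref{LEM:comp}\,(i), $z\le z'$ implies $u[z]\le u[z']$ while both exist. Therefore,
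\begin{equation}\label{sand}
z_1\le z\le z_2\quad\Longrightarrow\quad T(z)\ge\min\{T(z_1),T(z_2)\}.
\end{equation}

We will often restart the equation at a time $t_0$, possibly after a translation in time. If $0\le t_0+\tau<T(z)$, then $u^\tau=u[z](\cdot+\tau)$ satisfies $u^\tau=Z_\tau[z]+\I_{t_0}f(u^\tau)$ for $t\ge t_0$, where
\begin{equation}\label{Z}
Z_\tau[z](t)=z(t+\tau)+\int_0^{t_0+\tau}S(t+\tau-t')f(u[z](t'))\,dt'.
\end{equation}
This function is continuous in $(\tau,t,x)$. If $z\in\C^1$, then \eqref{kernel} shows that it is $C^1$ in $(\tau,t,x)$, with derivatives depending continuously on $z\in\C^1$. By comparison,
\begin{equation}\label{Zmon}
z'\ge z\quad\Longrightarrow\quad Z_\tau[z']-Z_\tau[z]\ge(z'-z)(\cdot+\tau).
\end{equation}

\begin{lemma}\label{LEM:reg}
Let $T=T(z)<\infty$, and suppose that $u[z]$ is bounded on $\Gamma(T,x_0)$. Then there is $\delta>0$ such that $u[z']$ is bounded on $\Gamma(T+\delta,x_0)\cap\{t<T(z')\}$ whenever $|z'-z|\le\delta$ for $t\le T+1$. In particular, $x_0$ is a blowup point if and only if $u[z]$ is unbounded on $\Gamma(T,x_0)$.
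\end{lemma}

\begin{proof}
Take $t_0=0$ in \eqref{Z}. For small $\delta$, the solutions $u[z']$ are uniformly bounded on $[0,\delta]$. Hence $Z_\delta[z']\to z$ uniformly on $[0,T]$ as $\delta\to0$. Now apply Lemma \ref{LEM:comp}\,(ii) to $u[z]$ and $u[z'](\cdot+\delta)$ on $\Gamma(T,x_0)\cap\{t+\delta<T(z')\}$.
\end{proof}

\begin{lemma}\label{LEM:strict}
Let $T=T(z)<\infty$, and suppose that $u=u[z]$ is unbounded from above in every neighborhood of $(T,x_0)$. If $z'\ge z$ and $z'(T,x_0)>z(T,x_0)$, then $T(z')<T$.
\end{lemma}

\begin{proof}
Suppose that $T(z')\ge T$. Choose $\rho\in(0,T)$ and $c>0$ such that $z'-z\ge c$ on $[T-\rho,T]\times B(x_0,2\rho)$, and restart at $t_0=T-\rho$. By \eqref{Zmon} and continuity in $\tau$, we have $Z_\tau[z]\le Z_0[z']$ on this set for some $\tau\in(0,\rho)$. Lemma \ref{LEM:comp}\,(i) then gives
\[
u(t+\tau,x)\le u[z'](t,x)\qquad\text{for }t_0\le t<T-\tau,\quad|x-x_0|\le2\rho-(t-t_0).
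\]
The right-hand side is bounded for $t\le T-\tau$. Thus $u$ is bounded from above near $(T,x_0)$, a contradiction.
\end{proof}

\subsection{Monotone families}

Let $\beta=\beta(t)$ be continuous on $[0,\infty)$ and positive for $t>0$. Given $z\in\C$, write $u_a=u[z+a\beta]$ and $T_a=T(z+a\beta)$. Let $A^+$ be the set of $a$ such that $T_a<\infty$ and $u_a$ is unbounded from above. Define $A^-$ in the same way with $-u_a$, and set $a_*=\inf A^+\in[-\infty,\infty]$.

\begin{proposition}\label{PROP:line}
We have $(a_*,\infty)\subset A^+\setminus A^-$ and $(-\infty,a_*)\subset A^-\setminus A^+$. The function $a\mapsto T_a$ is strictly decreasing on the first interval and strictly increasing on the second. In particular, it is finite and differentiable almost everywhere.
\end{proposition}

\begin{proof}
Let $a\in A^+$ and $b>a$. By compactness of $\T^d$ and Lemma \ref{LEM:strict}, we have $T_b<T_a$. Since $u_b\ge u_a$ and $u_a$ is bounded on $[0,T_b]$, it follows that $b\in A^+\setminus A^-$. The symmetric statement holds for $a\in A^-$ and $b<a$. It therefore suffices to show that $T_a=\infty$ for at most one $a$.

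Suppose that $T_a=T_b=\infty$ with $a<b$. Let $D(t)\ge0$ be the spatial mean of $u_b-u_a$. We have
\begin{equation}\label{fineq}
f(v)-f(w)\ge2^{1-p}(v-w)^p\qquad\text{for }v\ge w.
\end{equation}
Hence Jensen's inequality gives
\[
D\ge(b-a)\beta+Y,\qquad\text{where }Y(t)=2^{1-p}\int_0^t(t-t')D(t')^p\,dt'.
\]
Then $Y,Y'>0$ for $t>0$, and $Y''\ge2^{1-p}Y^p$. So $Y$ blows up in finite time, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:3}

The main step is the following deterministic criterion.

\begin{proposition}\label{PROP:main}
Let $z\in\C^1$ with $T=T(z)<\infty$, and let $\beta$ be as above. Suppose that $u=u[z]$ is bounded from below and that, for some $K\ge1$,
\begin{equation}\label{Lip}
T(z+\eta\beta)\ge T-K\eta\qquad\text{for all small }\eta>0.
\end{equation}
Then $u$ has ODE blowup with $\iota=1$.
\end{proposition}

We may assume that $\beta=1$. Indeed, restart at $t_0=T/2$, and let $c=\min_{[t_0,T]}\beta>0$. By \eqref{Zmon},
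\[
Z_0[z]\le Z_0[z]+c\eta\le Z_0[z+\eta\beta]\qquad\text{on }[t_0,T].
\]
In view of \eqref{sand}, the restarted datum $Z_0[z]$ satisfies \eqref{Lip} with $\beta=1$ and a new constant $K$.

In the next three subsections, we take $\beta=1$ and write $u_\eta=u[z+\eta]$. We fix $M$ such that $|z|+1\le M$ and $u\ge-M$ on $[0,T)$.

\subsection{Upper bound on the blowup rate}

\begin{lemma}\label{LEM:rate}
Let $c_0=\frac1{8K}$. There is $C>0$ such that, if $r=T-t$ is small and $0\le\eta\le c_0r$, then
\[
-M\le u_\eta(t,x)\le Cr^{-\al}\qquad\text{for all }x.
\]
\end{lemma}

\begin{proof}
The lower bound follows from $u_\eta\ge u$. Let $L\ge1$ be a Lipschitz constant of $z$ in $x$ on $[0,T]$. Set $\rho=c_0r/L$, $z'=z+\eta+L\rho$, and $w=u[z']$. By \eqref{Lip}, $T(z')\ge T-r/4$. Thus $w$ exists, and $w\ge-M$, on $[0,t+\rho]$. For $|y|\le\rho$, we have $z+\eta\le z'(\cdot,\cdot+y)$. By translation invariance and comparison,
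\begin{equation}\label{slide}
u_\eta(t,x)\le\min_{B(x,\rho)}w(t,\cdot).
\end{equation}

We bound the minimum by an average. The function $v=w-z'+2M$ is nonnegative, and $w\ge v-3M$. By \eqref{fineq},
\[
(\dt^2-\Delta)v=f(w)\ge2^{1-p}v^p-(3M)^p
\]
in the sense of distributions. Let $\psi$ be the probability density on $\R^d$ proportional to $\exp(-\langle(\cdot-x)/\rho\rangle)$, so that $|\Delta\psi|\les\rho^{-2}\psi$. Then $Y(t')=\int v(t')\psi$ is $C^2$, and Jensen's inequality gives
\[
Y''\ge2^{1-p}Y^p-C\rho^{-2}Y-(3M)^p.
\]
Hence $Y''\ge2^{-p}Y^p$ whenever $Y\ge C_1\rho^{-\al}$.

Suppose that $Y(t)\ge C_1\rho^{-\al}$. Then $Y$ blows up within time $O(Y(t)^{-1/\al})$, forward if $Y'(t)\ge0$ and backward if $Y'(t)\le0$. Since $Y$ is finite on $[t-\rho,t+\rho]$, we conclude that $Y(t)\les\rho^{-\al}$. Finally, $B(x,\rho)$ carries a fixed fraction of the mass of $\psi$, so the claim follows from \eqref{slide}.
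\end{proof}

In particular, $|u|\les(T-t)^{-\al}$ on all of $[0,T)$.

\subsection{Blowup limits}

Given $r_n\downarrow0$ and $x_n\in\R^d$, set
\[
u_n(t,x)=r_n^\al u(T+r_nt,x_n+r_nx),\qquad-T/r_n\le t<0.
\]
Define $z_n$ from $z$ in the same way, and extend both by zero to $t<-T/r_n$. Since $\al p=\al+2$, we have
\begin{equation}\label{un}
u_n=z_n+\I_{-\infty}f(u_n),\qquad|u_n|+|z_n|\les|t|^{-\al},\qquad\|z_n\|_{L^\infty}\to0.
\end{equation}
The contribution of the distant past is uniformly small:
\begin{equation}\label{tail}
\bigg|\int_{-\infty}^{-R}S(t-t')f(u_n(t'))\,dt'\bigg|\les\int_R^\infty\tau^{-\al-1}\,d\tau\les R^{-\al}\qquad\text{for }-R\le t<0.
\end{equation}

\begin{lemma}\label{LEM:cpt}
A subsequence of $u_n$ converges locally u\-ni\-form\-ly on $(-\infty,0)\times\R^d$ to a function $U$ satisfying $0\le U\les|t|^{-\al}$ and $U=\I_{-\infty}f(U)$.
\end{lemma}

\begin{proof}
By the local energy estimate, $\I_{-R}f(u_n)$ is bounded in $H^1_{\rm loc}((-R,0)\times\R^d)$. By \eqref{tail} and Rellich's theorem, a subsequence of $u_n$ is Cauchy in $L^1_{\rm loc}$.

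To upgrade the convergence, let $D=|u_n-u_m|$ and $e=|z_n|+|z_m|$. By \eqref{un}, we have $D\le e+\A D$, where $\A F=\I_{-\infty}(\Lambda|t|^{-2}F)$ for a constant $\Lambda$. Since $\A$ is positive and $D\les|t|^{-\al}$, we obtain
\[
D\le e+\A e+C\A^2\big(\ind_{\{t<-R\}}|t|^{-\al}\big)+\A^2\big(\ind_{\{t\ge-R\}}D\big).
\]
Note that $\A$ maps $|t|^{-\al}$ to a multiple of itself. Fix a compact subset of $\{t<0\}$. By dominated convergence, the first two terms tend to zero uniformly on this set as $n,m\to\infty$, and so does the third as $R\to\infty$. For fixed $R$, \eqref{E} bounds the last term by a constant times the $L^1$ norm of $D$ on a larger compact set.

Thus $u_n$ is locally uniformly Cauchy. We pass to the limit in \eqref{un} using \eqref{tail}. Lastly, $U\ge0$ because $u_n\ge-Mr_n^\al$.
\end{proof}

We record a consequence of \eqref{kernel}. Let $w=u[z']$ satisfy $|z'|\le M$ and $w\ge-M$ on $[0,t]$. Let $0<\rho\le t_1\le t$, and suppose that $w\ge A>0$ on $[t_1-\rho,t_1]\times B(x,t-t_1+\rho)$. Then
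\begin{equation}\label{slab}
w(t,x)\ge\tfrac12\rho^2A^p-M-\tfrac12t^2M^p.
\end{equation}

\begin{lemma}\label{LEM:pos}
Let $x_0$ be a blowup point.
\begin{itemize}
\item[(i)] If $x_n=x_0$, then every limit $U$ in Lemma \ref{LEM:cpt} is unbounded on $\Omega=\{-1\le t<0,\ |x|\le|t|\}$.
\item[(ii)] We have $u(t,x)\to+\infty$ as $(t,x)\to(T,x_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{tail} and the local uniform convergence on $\{t\le-1\}$, the functions $u_n-\I_{-1}f(u_n)$ converge to $U-\I_{-1}f(U)$ uniformly on $\Omega$. If $U$ were bounded on $\Omega$, then so would be $u_n$ for large $n$, by Lemma \ref{LEM:comp}\,(ii). Then $u$ would be bounded on $\Gamma(T,x_0)$, contrary to Lemma \ref{LEM:reg}.

(ii) Fix such a limit $U$. By (i), it is positive at some interior point $q$ of $\Omega$. Recall that $U=\I_{-\infty}f(U)$, that $U\ge0$ is continuous, and that the support of $\mu$ contains the unit sphere. Hence, if $U$ is positive at a point, then it is positive along every forward light ray from that point. Every point inside the forward light cone of $q$ is reached from $q$ by two light segments. So $U>0$ on the part of this open cone where $t<0$.

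The open cone contains the origin. Thus $U\ge2c>0$ on $[-2\eps,-\eps]\times B(0,5\eps)$ for some small $\eps,c>0$. With $\rho=\eps r_n$ and $n$ large, we obtain
\[
u\ge cr_n^{-\al}\qquad\text{on }[T-2\rho,T-\rho]\times B(x_0,5\rho).
\]
By \eqref{slab}, we have $u\ge c'r_n^{-\al}-C$ on $[T-\rho,T)\times B(x_0,3\rho)$, with $c',C>0$ independent of $n$. This proves (ii).
\end{proof}

\subsection{Estimating the gradient}

\begin{lemma}\label{LEM:flat}
We have $(T-t)^{\al+1}\|\nb u(t)\|_{L^\infty}\to0$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
By compactness, it suffices to work near a given $x_0\in\T^d$. If $x_0$ is not a blowup point, then $\nb u$ is bounded near $(T,x_0)$ by Lemma \ref{LEM:reg}, \eqref{grad}, and Gronwall's inequality.

Let $x_0$ be a blowup point. By Lemma \ref{LEM:pos}\,(ii), we can fix $\rho>0$ such that $u>0$ on $[T-\rho,T)\times B(x_0,3\rho)$. Restart at $t_0=T-\rho$, and put $Z=Z_0[z]$. Let $\omega$ be a nondecreasing modulus of continuity of $\nb Z$ in $x$ on $[t_0,T]$. Fix $(t,x)$ with $r=T-t$ small and $|x-x_0|\le\rho$, and let $|y|\le\rho$. Set
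\[
\eta=c_0r,\qquad\theta=\frac{|y|\,\omega(|y|)}\eta,\qquad w=\big(u(\cdot,\cdot+y)-u\big)+\theta(u_\eta-u).
\]

On the compact cone with vertex $(t,x)$ and base at time $t_0$, the functions $u$, $u(\cdot,\cdot+y)$, and $u_\eta$ are positive. Since $f$ is convex on $(0,\infty)$,
\[
\big(f(u(\cdot,\cdot+y))-f(u)\big)+\theta\big(f(u_\eta)-f(u)\big)\ge f'(u)w
\]
on this cone. Together with \eqref{Zmon} and the choice of $\theta$, this gives
\[
w-\I_{t_0}(f'(u)w)\ge Z(\cdot,\cdot+y)-Z+\theta\eta\ge y\cdot\nb Z.
\]
On the other hand, $y\cdot\nb u-\I_{t_0}(f'(u)\,y\cdot\nb u)=y\cdot\nb Z$. As $f'(u)\ge0$, Lemmas \ref{LEM:comp}\,(i) and \ref{LEM:rate} yield
\[
y\cdot\nb u(t,x)\le w(t,x)\les(1+\theta)r^{-\al}.
\]
Taking the supremum over $|y|=\sqrt r$, we obtain
\[
r^{\al+1}|\nb u(t,x)|\les\sqrt r+\omega(\sqrt r),
\]
which tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:main}]
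By Lemma \ref{LEM:flat}, we have $|\nb u_n|\les|t|^{-\al-1}$, and $\nb u_n\to0$ locally uniformly. Hence every limit $U$ in Lemma \ref{LEM:cpt} is independent of $x$, and
\[
U(t)=\int_{-\infty}^t(t-t')U(t')^p\,dt'.
\]
Thus $U''=U^p$, $U'\ge0$, and $U,U'\to0$ as $t\to-\infty$. It follows that $(U')^2=\frac2{p+1}U^{p+1}$. Therefore,
\begin{equation}\label{class}
U=0\qquad\text{or}\qquad U=\kappa(\tau-t)^{-\al}\ \text{ for some }\tau\ge0.
\end{equation}
Differentiating \eqref{un} with \eqref{kernel} and using dominated convergence, we also see that $\dt u_n\to\int_{-\infty}^tU^p=U'$ locally uniformly.

If $x_n=x_0$ is a blowup point, then Lemma \ref{LEM:pos}\,(i) forces $U=\kappa|t|^{-\al}$. Since $r_n$ was arbitrary, this proves (c) in Definition \ref{DEF}. A blowup point exists by compactness, so $\liminf_{t\uparrow T}(T-t)^\al\|u(t)\|_{L^\infty}\ge\kappa$. For the matching upper bound, let $x_n$ be a maximum point of $u(T-r_n,\cdot)$, and note that $U(-1)\le\kappa$ by \eqref{class}. This proves (b).
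\end{proof}

\subsection{ODE blowup for SNLW}\label{SUBSEC:3.4}

We now prove Theorem \ref{THM:1}. Let $z\in\C$ be the random datum of \eqref{SNLW}, and let $\zeta=\I(\Phi h)\in\C$ with $h\in L^2(\R_+\times\T^d)$. By the Cameron--Martin theorem, the laws of $z+a\zeta$, $a\in\R$, are mutually equivalent. By Fubini's theorem, we obtain:
\begin{itemize}
\item[($*$)] If a Borel set $\mathcal N\subset\C$ meets every line in the direction $\zeta$ in a Lebesgue null set, then $z\notin\mathcal N$ almost surely.
\end{itemize}
The sets used below are Borel. Indeed, $T$ is lower semicontinuous, and by this fact and \eqref{sand}, their defining conditions need only be tested at rational parameters.

\smallskip
\noindent\emph{Parts \textup{(i)} and \textup{(iii)}.}
Take $\zeta=\beta=\I(\ind_{[0,1]}(t))$. This is an allowed direction, since the constants lie in the range of $\Phi$, and $\beta>0$ for $t>0$. Let $\mathcal G$ be the set of $z\in\C$ such that
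\begin{itemize}
\item $T(z)<T(z-\eta\beta)$ for some $\eta>0$, and
\item \eqref{Lip} holds for some $K$.
\end{itemize}
By Proposition \ref{PROP:line}, the complement of $\mathcal G\cup(-\mathcal G)$ meets every line in the direction $\beta$ in a null set. So, by $(*)$, either $z$ or $-z$ lies in $\mathcal G$, almost surely. If $z\in\mathcal G$, then $T(z)<\infty$, and $u[z]\ge u[z-\eta\beta]$ is bounded from below on $[0,T(z))$. This proves (i). Under the assumptions of (iii), we have $z\in\C^1$, and Proposition \ref{PROP:main} applies.

\smallskip
\noindent\emph{Part \textup{(ii)}.}
Fix a countable family of smooth functions $F(t,x)=F_1(t)F_2(x)\ge0$ with the following property: for every point of $(0,\infty)\times\T^d$ and every neighborhood of it, some $F$ is positive at the point and supported in the neighborhood. Each $\zeta=\I F\ge0$ is an allowed direction. Let $\mathcal N_F^\pm$ be the set of $z$ such that
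\[
T(z+b\zeta)\le T(z)\ \text{ for all }b\in\R,\qquad T(z\pm b\zeta)<T(z)\ \text{ for all }b>0.
\]
If $z$ and $z\pm b\zeta$ were both in $\mathcal N_F^\pm$ for some $b>0$, then $T(z\pm b\zeta)<T(z)\le T(z\pm b\zeta)$. Thus $\mathcal N_F^\pm$ meets every line in the direction $\zeta$ at most once. By $(*)$, almost surely $z$ lies in none of these countably many sets.

Suppose that $u[z]$ has two distinct blowup points $x_1,x_2\in\T^d$. Choose $\rho>0$ much smaller than $T$ and their distance, and a unit vector $e$. Take $F$ which is positive at $(T-\rho,x_1+\rho e)$ and supported so close to this point that it vanishes on $\Gamma(T,x_2)$. Then $\zeta(T,x_1)>0$, while $\zeta=0$ on $\Gamma(T,x_2)$.

For every $b$, the solutions $u[z+b\zeta]$ and $u[z]$ agree on $\Gamma(T,x_2)$ while both exist. The latter is unbounded there by Lemma \ref{LEM:reg}, so $T(z+b\zeta)\le T$. Lemma \ref{LEM:strict}, applied at $x_1$ to $z$ or to $-z$, then shows that $z\in\mathcal N_F^+\cup\mathcal N_F^-$. This event has probability zero, and the proof of Theorem \ref{THM:1} is complete.
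\qed

\section{Generic blowup for the deterministic equation}\label{SEC:4}

In this section, $\beta=1$. We first show that the hypotheses of Proposition \ref{PROP:main} persist under perturbation. The idea is to use convexity again, now in time.

\begin{proposition}\label{PROP:open}
Let $z\in\C^1$. In the notation of Proposition \ref{PROP:line}, suppose that $a_*<0$ and that $T_a$ is differentiable at $a=0$. Let $T=T(z)$. Then every $z'\in\C^1$ which is sufficiently close to $z$ in $C^1([0,T+1]\times\T^d)$ satisfies the hypotheses of Proposition \ref{PROP:main}.
\end{proposition}

\begin{proof}
Fix $K\ge1$ such that $T_\eta\ge T-K\eta$ for small $\eta>0$. Fix $\eta_0>0$ such that $-2\eta_0>a_*$ and $T_{-\eta_0}<T+1$. If $|z''-z|\le\eps\le\eta_0$ for $t\le T+1$, then comparison and Proposition \ref{PROP:line} give
\begin{equation}\label{near}
T_\eps\le T(z'')\le T_{-\eps},\qquad u[z'']\ge u_{-2\eta_0}\ge-M\ \text{ on }[0,T(z'')).
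\end{equation}
Here $M$ is independent of $z''$, since $T_{-\eta_0}<T_{-2\eta_0}$. Also, $T_{\pm\eps}\to T$ as $\eps\to0$. It remains to prove \eqref{Lip} for $z'$.

We claim that each $x_0\in\T^d$ has a neighborhood $V$ and a constant $K'$ with the following property. If $z'$ is close to $z$, $\eta>0$ is small, and
\begin{equation}\label{bad}
T(z'+\eta)<T(z')-K'\eta,
\end{equation}
then $u[z'+\eta]$ is bounded on $[0,T(z'+\eta))\times V$. Given the claim, cover $\T^d$ by finitely many such neighborhoods. With the largest $K'$, \eqref{bad} would make $u[z'+\eta]$ bounded on its whole interval of existence, which is impossible. So the claim implies \eqref{Lip}.

If $x_0$ is not a blowup point of $u=u[z]$, the claim follows from Lemma \ref{LEM:reg} and \eqref{near}. Let $x_0$ be a blowup point. Proposition \ref{PROP:main} applies to $z$, so $u\ge2c\rho^{-\al}$ on $[T-3\rho,T-2\rho]\times B(x_0,8\rho)$ for all small $\rho$, with a fixed $c>0$. By Lemma \ref{LEM:comp}\,(ii), \eqref{near}, and \eqref{slab}, we can fix small $\rho,\delta>0$ such that $|z''-z|\le\delta$ implies
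\begin{equation}\label{pos}
|T(z'')-T|\le\tfrac\rho4,\qquad u[z'']>0\ \text{ on }[T-2\rho,T(z''))\times B(x_0,4\rho).
\end{equation}

Restart at $t_0=T-\rho$, and consider the functions \eqref{Z} for $t\in[t_0,T+\rho]$. Choose $\eta_1\le\delta/2$ so small that $\tau_1:=2K\eta_1\le\rho/2$, that $T_{3\eta_1/2}\ge T-\frac32K\eta_1$, and that
\[
\sup_{|\tau|,|\tau'|\le\tau_1}\big\|\partial_\tau Z_\tau[z]-\partial_\tau Z_{\tau'}[z]\big\|_{L^\infty}\le\frac1{8K}.
\]
If $z'$ is close enough to $z$ in $C^1$, then this supremum is at most $\frac1{4K}$ for $z'$. By \eqref{near}, we also have
\[
T(z'+\eta_1)\ge T-\tfrac32K\eta_1>T(z')-\tau_1.
\]
Moreover, Lemma \ref{LEM:comp}\,(ii) gives $Z_0[z'+\eta]\le Z_0[z']+C_1\eta$ for small $\eta$, with $C_1$ independent of $z'$.

Given a small $\eta>0$, set $\lambda=2C_1\eta/\eta_1\le\frac12$ and $\tau_2=\lambda\tau_1/(1-\lambda)$. Then $\tau_2\le\tau_1$ and $\tau_2\le K'\eta$, where $K'=8KC_1$. Define
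\[
w(t)=(1-\lambda)\,u[z'](t+\tau_2)+\lambda\,u[z'+\eta_1](t-\tau_1).
\]
Under \eqref{bad}, $w$ is continuous on the closed interval $[t_0,T(z'+\eta)]$. By \eqref{pos}, both terms are positive on the causal set
\[
\Omega=\{t_0\le t<T(z'+\eta),\ |x-x_0|\le3\rho-(t-t_0)\}.
\]
Using the convexity of $f$, \eqref{Zmon}, and the relation $(1-\lambda)\tau_2=\lambda\tau_1$, we obtain on $\Omega$
\begin{align*}
w-\I_{t_0}f(w)&\ge(1-\lambda)Z_{\tau_2}[z']+\lambda Z_{-\tau_1}[z']+\lambda\eta_1\\
&\ge Z_0[z']-\frac{\lambda\tau_1}{4K}+\lambda\eta_1=Z_0[z']+C_1\eta\ge Z_0[z'+\eta].
\end{align*}
Hence $-M\le u[z'+\eta]\le w$ on $\Omega$. This proves the claim with $V=B(x_0,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
For $s>1+\frac d2$, the free wave $z$ depends continuously on $(\phi_0,\phi_1)\in\HH^s$ in the $C^1$ norm on bounded time intervals. On $\T^d$, adding $a$ to $\phi_0$ adds $a$ to $z$. Thus (i) follows from Propositions \ref{PROP:line}, \ref{PROP:open}, and \ref{PROP:main}, applied to $\pm(z+a)$.

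We reduce (ii) to the periodic case. Let $z$ be a free wave on $\R^d$ with $T=T(z)<\infty$, and set $H=T+1$. By Lemma \ref{LEM:comp}\,(ii), there is $\eps>0$ such that a solution is bounded by $1$ on any cone of height at most $H$ on which its datum is bounded by $3\eps$. Choose $R$ such that $|z|\le\eps$ for $t\le H$ and $|x|\ge R$.

Take $\chi,\chi_1\in C_c^\infty(\R^d;[0,1])$ such that $\chi=1$ on $B(0,R+2H)$ and $\chi_1=1$ within distance $H$ of $\operatorname{supp}\chi$. The free wave $\zeta$ with data $(\chi_1,0)$ equals $1$ on $[0,H]\times\operatorname{supp}\chi$. Fix a large period, and let $\Pi$ denote periodization. Put $z^\sharp=\Pi(\chi z)$.

Let $|a|$ be small, and let $z'$ be close to $z+a\zeta$ in $C^1([0,H]\times\R^d)$. Then $z''=a+\Pi(\chi(z'-a))$ is close to $z^\sharp+a$ in $C^1$. Up to time $H$, the solutions $u[z']$ and $u[z'']$ agree for $|x|\le R+H$. They are bounded, together with their gradients, on the rest of $\R^d$ and of the period cell, respectively. Hence, if one of them blows up before time $H$, then both blow up at the same time, and one has ODE blowup if and only if the other does. In particular, $T(z^\sharp)=T$.

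By symmetry, we may assume that $u[z^\sharp]$ is unbounded from above. Then $a_*\le0$ for the line through $z^\sharp$, and $T(z^\sharp+a)<T$ for $a>0$. Proposition \ref{PROP:open} applies to $z^\sharp+a$ for almost every $a>0$. Therefore, $(\phi_0+a\chi_1,\phi_1)\in\mathcal O$ for almost every small $a>0$.
\end{proof}

\section{The truncated Wick ordered SNLW}\label{SEC:5}

We prove Theorem \ref{THM:3}. The nonlinearity $F(t,u)=H_k(u;\sigma_N(t))$ is odd in $u$ but is not monotone. We restore the comparison principle on short intervals by adding a mass.

Fix a bounded range of times. Since $\sigma_N$ is $C^1$ and $k$ is odd, there are $m,A,C_0>0$ such that $g=F+m^2u$ satisfies
\begin{equation}\label{g}
\partial_ug>0,\qquad|\dt g|\le C_0\,\partial_ug,\qquad g(t,\cdot)\text{ is convex on }[A,\infty).
\end{equation}
The fundamental solution of $\dt^2-\Delta+m^2$ on $\R^2$ is
\[
\frac{\cos\big(m\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}}\,\ind_{\{|x|<t\}}.
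\]
For $t\le1/m$, it is nonnegative and has mass at most $t$. Let $\I^m$ be the associated Duhamel operator.

By countability, it suffices to consider the event $t_1<T<t_2$ for a fixed interval with $t_2=t_1+1/m$. On this interval,
\begin{equation}\label{KG}
u=z+\I^m_{t_1}g(u),
\end{equation}
where $z$ solves the linear Klein--Gordon equation with forcing $\PP_N\xi$ and data $(u,\dt u)(t_1)$. The function $z$ is $C^1$ in $t$ and smooth in $x$. Conditionally on the noise up to time $t_1$, it is Gaussian, and
\[
\beta(t)=m^{-2}\big(1-\cos m(t-t_1)\big)
\]
is a Cameron--Martin direction which is positive on $(t_1,t_2]$. We apply Sections \ref{SEC:2} and \ref{SEC:3} to \eqref{KG}, with $t_1$ as the initial time and with blowup meaning blowup before $t_2$. The following points are the only ones that change.

\smallskip
\noindent(1) \emph{Translations in time.}
In Lemma \ref{LEM:reg}, replacing $g(t,\cdot)$ by $g(t+\delta,\cdot)$ adds an $O(\delta)$ error to the Gronwall argument. In Lemma \ref{LEM:strict}, we use $w=u(\cdot+\tau)+C_0\tau$ in place of $u(\cdot+\tau)$. By \eqref{g}, we have $g(t+\tau,v)\le g(t,v+C_0\tau)$ for all $v$. Thus $w-\I^m_{t_0}g(w)\le Z_\tau[z]+C_0\tau$, and the proof goes through.

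\smallskip
\noindent(2) \emph{Monotone families.}
We use only the first paragraph of the proof of Proposition \ref{PROP:line}. It shows that $A^\pm$ are half-lines, possibly empty or all of $\R$, on which $T_a$ is strictly monotone. As in Subsection \ref{SUBSEC:3.4}, almost surely on the event $T<t_2$, either $z$ or $-z$ satisfies the hypotheses of Proposition \ref{PROP:main}.

\smallskip
\noindent(3) \emph{The rate.}
In Lemma \ref{LEM:rate}, we now have $(\dt^2-\Delta)v=F(t,w)+m^2z'\ge cv^k-C$. This is the inequality used there, up to constants.

\smallskip
\noindent(4) \emph{Blowup limits.}
Set $G=F(t,u)-u^k+m^2z$. Then $u=\tilde z+\I_{t_1}f(u)$, where $\tilde z=z+\I_{t_1}G$ and $\I$ is the massless operator. By (3),
\[
|G|\les1+|u|^{k-2}\les(T-t)^{\al-2},
\]
so $\tilde z$ is bounded on $[t_1,T)$. Apart from Lemma \ref{LEM:reg}, the proofs of Lemmas \ref{LEM:cpt} and \ref{LEM:pos} use only that the datum is bounded and continuous. They therefore apply with $\tilde z$.

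\smallskip
\noindent(5) \emph{The derivatives.}
By Lemma \ref{LEM:pos}\,(ii), we have $u>A$ near each blowup point. By \eqref{g}, the proof of Lemma \ref{LEM:flat} then applies to \eqref{KG}. It follows that $|\nb G|\les(T-t)^{\al-3}$. By \eqref{kernel}, this gives $\|\dt\tilde z(t)\|_{L^\infty}=o((T-t)^{-\al-1})$. So the rescalings of $\tilde z$ tend to zero in $C^1_{\rm loc}$, as needed at the end of the proof of Proposition \ref{PROP:main}.

\smallskip
Hence $u$ has ODE blowup almost surely on the event $t_1<T<t_2$. This proves Theorem \ref{THM:3}.
\qed

\end{document}
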